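\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Sobolev problem in basins]
{Absolute Continuity of the Spectrum of the Sobolev Problem
in Basins with Sloping Shores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose $\Omega\subset\mR^{n+1}$ is a basin whose flat lid and smooth bottom meet transversally. We prove that the operator $\Delta^{-1}\partial_z^2$ on $H_0^1(\Omega)$, which governs Sobolev's problem
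\[
\partial_t^2\Delta u+\partial_z^2u=0,\qquad u|_{\partial\Omega}=0,
\]
has purely absolutely continuous spectrum in the whole range of frequencies for which the bottom is subcritical. No symmetry of $\Omega$ and no property of the ray dynamics is assumed. If $\Omega$ is convex, one subcritical point of the shoreline suffices. For star-shaped basins we also obtain a uniform resolvent estimate, which covers the Neumann problem describing three-dimensional internal waves.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge1$, let $D\subset\mR^n$ be a bounded connected open set with $C^\infty$ boundary, and let $h\in C^\infty(\overline D)$ be positive in $D$, with $h=0$ and $\nabla h\ne0$ on $\partial D$. The domain
\[
\Omega:=\{(x,z):x\in D,\ 0<z<h(x)\}
\]
is called a \textit{basin}. Its boundary consists of two faces, the \textit{lid} $z=0$ and the \textit{bottom} $z=h(x)$, and of the \textit{shoreline} $\partial D\times\{0\}$.

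Let $H$ be either $H_0^1(\Omega)$ or $H^1(\Omega)/\mC$, with the inner product $(u,v)=\int_\Omega\nabla u\cdot\nabla\bar v$. The formula
\[
(Au,v)=\int_\Omega\partial_zu\,\partial_z\bar v
\]
defines a bounded self-adjoint operator on $H$, denoted by $A_{\rm D}$ in the first case and by $A_{\rm N}$ in the second. Rapidly oscillating test functions show that its spectrum is $[0,1]$. The equation $u''+A_{\rm D}u=0$ is the first boundary value problem for Sobolev's equation of a rotating fluid \cite{S54}.

The operator $A_{\rm N}$ describes internal waves in a uniformly stratified fluid. Indeed, their velocity satisfies $v''+\mathbb PQ\mathbb Pv=0$, where $\mathbb P$ is the Leray projection and $Q$ takes the vertical component. Off their kernels, $\mathbb PQ\mathbb P$ and $A_{\rm N}$ are unitarily equivalent to $Q\mathbb PQ$ and $Q-Q\mathbb PQ$. So $\mathbb PQ\mathbb P$ and $I-A_{\rm N}$ have the same spectral type on $(0,1)$.

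The problem of finding the spectral type of $A$ goes back to Sobolev. In the plane it is tied to the circle map of John \cite{J41}, see Ralston \cite{R73}. After the work of Colin de Verdi\`ere and Saint-Raymond \cite{CS20} on a model without boundary, Dyatlov, Wang, and Zworski \cite{DWZ25} proved absolute continuity and limiting absorption for a class of smooth planar domains under a Morse--Smale condition. Characteristic corners and subcritical channels were treated in \cite{L24,LWW}, and decaying solutions in some planar domains with corners were constructed in \cite{T10}. All these results are two-dimensional.

Much less is known in three dimensions. In ellipsoids the eigenmodes are complete, see \cite{BR17,CV23} for the velocity formulation. The wedge solutions of Wunsch \cite{W69} suggest that a gently sloping shore should produce continuous spectrum instead. The closest rigorous result is due to Troitskaya \cite{T94}, who found intervals of purely continuous spectrum of $A_{\rm D}$ for certain concrete three-dimensional domains with edges. To the best of our knowledge, the spectral type for a general basin, and in particular the possibility of singular continuous spectrum, has remained undetermined.

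We settle this question for $A_{\rm D}$ at all subcritical frequencies, using an idea of A.~Karlovich, Yu.~Karlovich, and Lebre \cite{KKL}. They write a shift as $\alpha(r)=re^{\omega(r)}$, so that it acts on $r^{i\xi}$ as multiplication by $e^{i\omega(r)\xi}$, and they freeze $\omega$ at the fixed points. Two conditions then yield Fredholmness: a binomial functional operator should be invertible, and a scalar Mellin symbol should not vanish. In a basin, reflection of characteristics produces a shift whose fixed points form the shoreline. In the energy space its frozen symbol $1-e^{i\omega\xi}$ does have real zeros. These zeros move with the spectral parameter, and so their contributions vanish on the singular spectrum. What remains is controlled by the Neumann series of the functional operator in a space with a stronger weight. The theorems of \cite{KKL} are one-dimensional, and we use their method only.

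A point of the bottom or of the shoreline lying over $x$ is \textit{subcritical} for $\lambda\in(0,1)$ if $\lambda<(1+|\nabla h(x)|^2)^{-1}$. Put
\[
\lambda_*:=\Big(1+\max_{\overline D}|\nabla h|^2\Big)^{-1},\qquad
\lambda^*:=\Big(1+\min_{\partial D}|\nabla h|^2\Big)^{-1}.
\]
For $\lambda<\lambda_*$ the whole bottom is subcritical, and for $\lambda<\lambda^*$ at least one point of the shoreline is. We call $\Omega$ \textit{star-shaped} if, after a horizontal translation, $h-x\cdot\nabla h>0$ on $\overline D$. Every convex basin is star-shaped. Let $J:H\to L^2(\Omega)$ be the embedding, where a class in $H^1(\Omega)/\mC$ is sent to its representative with zero mean.

The first result applies to both boundary conditions.

\begin{thm}\label{th:star}
Suppose $\Omega$ is star-shaped and $A\in\{A_{\rm D},A_{\rm N}\}$. For every compact set $K\subset(0,\lambda_*)$,
\[
\sup\big\{\|J(\zeta-A)^{-1}J^*\|:\ \re\zeta\in K,\ \im\zeta\ne0\big\}<\infty.
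\]
In particular, $A$ is purely absolutely continuous on $(0,\lambda_*)$.
\end{thm}

The principal result is the following theorem.

\begin{thm}\label{th:main}
Suppose $\Omega\subset\mR^{n+1}$ is a basin.
\begin{enumerate}
\item[{\rm(a)}] The operator $A_{\rm D}$ is purely absolutely continuous on $(0,\lambda_*)$.
\item[{\rm(b)}] If $\Omega$ is convex, then $A_{\rm D}$ is purely absolutely continuous on $(0,\lambda^*)$.
\end{enumerate}
\end{thm}

Part (a) allows islands and arbitrary subcritical relief, whether or not rays are trapped. Part (b) allows supercritical and characteristic portions of the bottom. Since $J$ is compact, the Riemann--Lebesgue lemma shows that a solution of $u''+A_{\rm D}u=0$ tends to zero in $L^2(\Omega)$ whenever its data have spectral support in a compact part of these intervals.

Here is the plan. Section~\ref{s:shift} introduces the shift, its Mellin modes, and the functional operator. Section~\ref{s:star} contains the proof of Theorem~\ref{th:star}, in which the generator of the dilations at the shoreline is extended to a conjugate operator. In Section~\ref{s:loc} we show that generalized eigenfunctions of the singular spectrum decay at a subcritical point of the shoreline. Section~\ref{s:Carleman} supplies two Carleman arguments. One of them turns this decay into vanishing, and the other moves the zero set along the faces. In Section~\ref{s:ac} we spread the zero set over $\Omega$ and prove Theorem~\ref{th:main}.

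We make no claim outside the stated intervals, or for $A_{\rm N}$ in basins that are not star-shaped.

\section{The shift at the shoreline}\label{s:shift}
\subsection{The Lorentzian form}
For $\zeta$ near $(0,1)$ put
\[
c=c(\zeta):=\big(\zeta/(1-\zeta)\big)^{1/2},\qquad P=P_\zeta:=c^2\Delta_x-\partial_z^2.
\]
For $\zeta=\lambda\in(0,1)$ let $\fg(\xi,\eta):=c^2\xi_x\cdot\eta_x-\xi_z\eta_z$. A hypersurface with conormal $\nu$ is \textit{spacelike} if $\fg(\nu,\nu)<0$. A vector $(x,z)$ is \textit{timelike} if $|x|<c|z|$, and \textit{null} if $|x|=c|z|$. The lid is spacelike, and the bottom is spacelike exactly over
\[
D_\lambda:=\{x\in D:c|\nabla h(x)|<1\}.
\]

\subsection{Logarithmic coordinates}\label{s:coord}
Fix a compact interval $\mathcal I\subset(0,\lambda^*)$ and a point $p_0$ of the shoreline at which $|\nabla h|$ is minimal. Complete $r:=h(x)$ to smooth horizontal coordinates $(r,y)$ centered at $p_0$, with $y\in\mR^{n-1}$. Choose $r_0$ so small that $c(\lambda)|\nabla h|<1$ for $r,|y|\le r_0$ and $\lambda\in\mathcal I$. By a \textit{cutoff} we mean a smooth function $\chi=\chi_0(r)\chi_1(y)$ supported in $\{r,|y|<r_0\}$, both of whose factors equal $1$ near $0$.

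Put $\rho:=\log r$ and $\sigma:=z/r\in(0,1)$. Then $dx\,dz=\jmath(r,y)r^2d\rho\,dy\,d\sigma$ with a smooth $\jmath>0$, and
\[
r\partial_z=\partial_\sigma,\qquad r\partial_r=\partial_\rho-\sigma\partial_\sigma.
\]
Thus $L:=-r^2P$ is a quadratic polynomial in $\partial_\sigma,\partial_\rho,r\nabla_y$ whose coefficients are smooth in $(r,y,\sigma)$ up to $r=0$. The coefficient of $\partial_\sigma^2$ is $1-c^2|\nabla h|^2\sigma^2\ne0$. Freezing the slope at $r=0$ gives
\begin{equation}\label{eq:freeze}
L=L_0+rL_1,\qquad L_0:=r^2(\partial_z^2-\kappa^2\partial_r^2),\qquad
\kappa(y,\zeta):=c(\zeta)|\nabla h|_{r=0}.
\end{equation}
Here $L_1$ is a second order operator in $\partial_\sigma,\partial_\rho,\nabla_y$ with coefficients of the same kind. The variable $y$ is only a parameter in $L_0$.

\subsection{Exponential representation and Mellin modes}
The solution $F(r+\kappa z)-F(r-\kappa z)$ of $L_0v=0$ vanishes on the lid. It vanishes on the bottom if and only if $F$ is invariant under the shift
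\[
\alpha(r)=re^{\omega},\qquad \omega=\omega(y,\zeta):=\log\frac{1+\kappa}{1-\kappa}.
\]
We have $\omega>0$ and $\partial_\lambda\omega>0$ for $\lambda\in\mathcal I$. The zeros of the symbol $1-e^{i\omega\xi}$ are $\xi_k:=2\pi k/\omega$, $k\in\mathbb Z$. For $k\ne0$ they give the modes
\[
e_k:=(r+\kappa z)^{i\xi_k}-(r-\kappa z)^{i\xi_k},
\]
which are the wedge solutions of \cite{W69}.

\begin{lem}\label{le:flux}
Let $\lambda\in\mathcal I$, and let $\theta(\rho)$ be smooth, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. For $k,l\ne0$,
\[
\iint e_l\,L_0(\theta e_k)\,d\rho\,d\sigma=-4\pi ik\kappa\,\delta_{l,-k}.
\]
\end{lem}
\begin{proof}
By Green's formula in $(r,z)$, the integral equals
\[
-\kappa^2\int_0^r(e_l\partial_re_k-e_k\partial_re_l)\,dz
\]
for all large $r$. This expression is homogeneous in $r$ of degree $i(\xi_k+\xi_l)$, so it vanishes unless $l=-k$. In that case, with $s_\pm:=r\pm\kappa z$, the integrand is
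\[
2i\xi_k(s_+^{-1}+s_-^{-1})+\kappa^{-1}\partial_z\big[(s_-/s_+)^{i\xi_k}-(s_+/s_-)^{i\xi_k}\big].
\]
The bracket vanishes at $z=0$ and $z=r$. The first term integrates to $2i\xi_k\omega/\kappa=4\pi ik/\kappa$.
\end{proof}

\subsection{The binomial functional operator}
Let $\lambda\in\mathcal I$. We consider distributions in $(\rho,y)\in\mR^n$ supported over a compact subset of $\{|y|<r_0\}$. Let $\cY^\gamma$ consist of those that belong to $e^{\gamma\rho}H^{-N}(\mR^n)$ for some $N$. Let $\cX^\gamma$ consist of the functions of $\sigma$ that, for each $j$, belong to $C^j([0,1];e^{\gamma\rho}H^{-N})$ for some $N$. Put
\[
(Wg)(\rho,y):=g(\rho-\omega(y),y).
\]

\begin{lem}\label{le:FO}
If $\gamma>0$, then $I-W$ is invertible on $\cY^\gamma$, and $(I-W)^{-1}=\sum_{j\ge0}W^j$.
\end{lem}
\begin{proof}
We have $e^{-\gamma\rho}W^je^{\gamma\rho}=e^{-j\gamma\omega(y)}W^j$. Apply the transpose of this operator to a function in $H^N$. Each differentiation produces at most a factor $C(1+j)$. By duality, the norm of $W^j$ in $e^{\gamma\rho}H^{-N}$ is at most $C(1+j)^Ne^{-j\gamma\min\omega}$.
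\end{proof}

If $v|_{\sigma=0}=0$, $\partial_\sigma v|_{\sigma=0}=g$, and $L_0v=f$, then d'Alembert's formula reads
\begin{equation}\label{eq:dA}
v=K_0g+K_1f,
\end{equation}
where
\begin{align*}
K_0g&:=\frac1{2\kappa}\int_{\log(1-\kappa\sigma)}^{\log(1+\kappa\sigma)}g(\rho+s,y)\,ds,\\
K_1f&:=\frac1{2\kappa}\int_0^\sigma
\int_{\log\frac{1-\kappa\sigma}{1-\kappa\sigma'}}^{\log\frac{1+\kappa\sigma}{1+\kappa\sigma'}}
f(\rho+s,y,\sigma')\,ds\,d\sigma'.
\end{align*}
These operators are averages of bounded translations in $\rho$ that depend smoothly on $y$ and on the parameters. Hence $K_0:\cY^\gamma\to\cX^\gamma$ and $K_1:\cX^\gamma\to\cX^\gamma$ for every $\gamma$. Mollification in $(\rho,y)$ extends \eqref{eq:dA} to $v\in\cX^\gamma$.

\section{Resolvent estimates in star-shaped basins}\label{s:star}
\subsection{A weighted norm}
Let $\ell(x):=\operatorname{dist}(x,\partial D)\asymp h(x)$. In a collar $\ell\le\ell_0$ where $\ell$ is smooth, write $\partial_\ell:=\nabla\ell\cdot\nabla_x$, and let $\nabla'$ be the component of $\nabla_x$ orthogonal to $\nabla\ell$. The vector field
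\[
V:=\ell\partial_\ell+\frac{\ell\,\partial_\ell h}{h}\,z\partial_z
\]
is smooth up to the shoreline and tangent to both faces. Since $\ell\,\partial_\ell h/h=1+O(\ell)$, its linear part at the shoreline generates the dilations of the normal planes. Put
\[
\|u\|_S^2:=\int_\Omega\ell|\nabla u|^2+\int_{\Omega\cap\{\ell<\ell_0\}}|\nabla'u|^2.
\]
Decreasing $\ell_0$ gives an equivalent norm.

\begin{lem}\label{le:Hardy}
For $u\in H$ we have $\int_\Omega\ell^{-1}|Ju|^2\le C\int_\Omega\ell|\nabla u|^2$.
\end{lem}
\begin{proof}
The field $V/\ell$, cut off to the collar, is bounded and tangent to the faces, and its divergence is $\ell^{-1}+O(1)$. Integrating this divergence against $|u|^2$ and using the Cauchy--Schwarz inequality, we get
\[
\int\ell^{-1}|u|^2\le C\int\big(\ell|\nabla u|^2+|u|^2\big)\qquad(u\in H^1(\Omega)).
\]
By this and Rellich's theorem, a sequence on which the right side is bounded is precompact in $L^2(\Omega)$. The usual contradiction argument removes the last term, because a constant with zero mean or zero trace vanishes.
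\end{proof}

\subsection{A positive commutator}
Let $X$ be a smooth real vector field on $\overline\Omega$, tangent to the faces and zero on the shoreline. Let $U_s$ denote composition with its flow, and let $m\in C^\infty(\overline\Omega)$ be real. For a sesquilinear form $T$ on $H$ put
\[
T'(u,v):=\frac d{ds}\Big|_{s=0}T(U_su,U_sv)+T(mJu,v)+T(u,mJv).
\]
Let $\fq_\zeta(u,v):=((\zeta-A)u,v)$. A change of variables shows that $T(U_s\cdot,U_s\cdot)$ is smooth in $s$, in the norm of forms on $H$, for $T=\fq_\zeta$ and $T=\fq_\zeta'$.

\begin{lem}\label{le:comm}
Suppose $\Omega$ is star-shaped and $\lambda_0\in(0,\lambda_*)$. Then $X$ and $m$ can be chosen so that
\[
\fq'_\lambda(u,u)\ge C^{-1}\|u\|_S^2,\qquad
|\fq'_\zeta(u,v)|+|\fq''_\zeta(u,v)|\le C\|u\|_S\|v\|_S
\]
for real $\lambda$ near $\lambda_0$ and for $|\zeta|\le2$.
\end{lem}
\begin{proof}
After rescaling $z$, the form $\fq_{\lambda_0}(u,u)$ is a positive multiple of $\int q$, where $q:=|\nabla_xu|^2-|u_z|^2$, and $\vartheta:=\max|\nabla h|<1$. We omit the multiple and write $u$ for $Ju$. Then
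\[
\tfrac12\fq'_{\lambda_0}(u,u)=\int\big(Q_X+mq+\re u\,\fg(dm,d\bar u)\big),
\]
where $Q_X:=\re\sum_j\fg(dX^j,d\bar u)\partial_ju-\frac12q\dv X$. For a real function $a$,
\begin{equation}\label{eq:prod}
Q_{aX}=aQ_X+\re\fg(da,d\bar u)Xu-\tfrac12(Xa)q.
\end{equation}

Away from the shoreline we use a corrected Rellich--Morawetz field,
\[
X_1:=x\cdot\nabla_x+z\partial_z-\varphi\partial_z,\qquad
\varphi:=(h-x\cdot\nabla h)\frac{\sinh(kz/h)}{\sinh k}.
\]
It is bounded and tangent to the faces. Since $\vartheta<1$ and $\sinh\le\cosh$, for a large fixed $k$ we have $\varphi_z-|\nabla_x\varphi|\ge(C\ell)^{-1}$. By \eqref{eq:prod},
\begin{equation}\label{eq:X1}
Q_{X_1}+\tfrac{n-1}2q=\tfrac12\varphi_z|\nabla u|^2-\re u_z\nabla_x\varphi\cdot\nabla_x\bar u
\ge(C\ell)^{-1}|\nabla u|^2.
\end{equation}

In the collar we use $X_2:=-aV$, where $a:=(\ell+\delta)^{-1}$ and $0<\delta<\ell_0$. Since $Q_V=-|\nabla'u|^2+O(\ell)|\nabla u|^2$, formula \eqref{eq:prod} gives
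\begin{align*}
Q_{X_2}={}&a|\nabla'u|^2+\tfrac12a^2\ell\big(|u_\ell|^2+|u_z|^2-|\nabla'u|^2\big)\\
&+a^2z\re\bar u_\ell u_z+O(a\ell)|\nabla u|^2.
\end{align*}
Here $z\le\vartheta\ell$, $a\ell\le1$, and $a\ell\le2\ell_0a^2\ell$. So, for small $\ell_0$ and uniformly in $\delta$,
\begin{equation}\label{eq:X2}
Q_{X_2}\ge C^{-1}\big(a|\nabla'u|^2+a^2\ell|\nabla u|^2\big).
\end{equation}

Given $\eps>0$, choose $\delta$ and a smooth function $0\le\theta(\ell)\le1$ such that $\theta=0$ for $\ell\le\delta$, $\theta=1$ for $\ell\ge\ell_0$, and $|\theta'|\le\eps/\ell$. Put
\[
X:=\theta X_1+(1-\theta)X_2,\qquad m:=(n-1)\theta/2.
\]
The terms containing $\theta'$ are supported in $\ell\ge\delta$ and are bounded by $C\eps\ell^{-1}(|\nabla u|^2+|u|^2)$, with $C$ independent of $\delta$. In that region $a^2\ell\ge(4\ell)^{-1}$. For small $\eps$, estimates \eqref{eq:X1}, \eqref{eq:X2} and Lemma~\ref{le:Hardy} therefore give the lower bound at $\lambda_0$.

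We turn to the upper bound. The terms involving $m$ contain gradients only away from the shoreline, so Lemma~\ref{le:Hardy} bounds them. The flow of $X$ fixes the shoreline. Its differential there is the identity on the tangent space and a homothety on the two-dimensional normal plane. The form $\fq_\zeta$ has no mixed normal-tangential terms, and its normal part is invariant under such homotheties. Hence, on the shoreline, only the tangential block of the coefficient matrix of $\fq_\zeta(U_s\cdot,U_s\cdot)$ depends on $s$. The $s$-derivatives of all other entries are $O(\ell)$, which proves the upper bound. Since $\fq'_\zeta$ is affine in $\zeta$, the lower bound persists near $\lambda_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:star}}
We use Mourre's differential inequality \cite{M81} in its weakly conjugate version \cite{BKM96}. Let $\zeta=\lambda+i\eta$ with $\lambda$ near $\lambda_0$ and $0<\eta\le1$. For $0\le\eps\le1$ put $T:=\fq_\zeta+i\eps\fq_\zeta'$. Then
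\[
\im T(u,u)=\eta\|u\|^2+\eps\fq'_\lambda(u,u).
\]
So, for unit vectors $f,g\in L^2(\Omega)$, there are unique $u,v\in H$ such that
\[
T(u,\cdot)=(f,J\cdot)_{L^2},\qquad T(\cdot,v)=(J\cdot,g)_{L^2}.
\]
Define $F_\eps f:=Ju$. The operator $F_\eps$ is smooth in $\eps$, and $F_0=J(\zeta-A)^{-1}J^*$. By Lemma~\ref{le:comm},
\begin{equation}\label{eq:quad}
\|u\|_S^2+\|v\|_S^2\le C\eps^{-1}\|F_\eps\|.
\end{equation}
Together with Lemma~\ref{le:Hardy}, this gives $\|F_1\|\le C$.

Differentiate at $s=0$ the identity
\[
T(U_su,U_sU_{-s}v)-T(u,U_{-s}v)=(JU_su,g)_{L^2}-(f,JU_{-s}v)_{L^2}.
\]
The left side yields the first term of $T'(u,v)$. The right side yields a quantity bounded by $\|Xu\|_{L^2}+\|Xv\|_{L^2}$. The two other terms of $T'(u,v)$ are bounded by $C(\|Ju\|_{L^2}+\|Jv\|_{L^2})$. As $|X|\le C\ell$, we obtain $|T'(u,v)|\le C(\|u\|_S+\|v\|_S)$.

Now $\partial_\eps(F_\eps f,g)_{L^2}=-i\fq'_\zeta(u,v)$ and $\fq'_\zeta=T'-i\eps\fq''_\zeta$. By \eqref{eq:quad},
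\[
\|\partial_\eps F_\eps\|\le C\eps^{-1/2}(1+\|F_\eps\|).
\]
Gronwall's inequality gives $\|F_0\|\le C$, uniformly in $\zeta$. Taking adjoints and covering $K$ by finitely many intervals proves the estimate. Since $J^*$ has dense range, absolute continuity follows from Stone's formula.
\qed

\section{Localization of generalized eigenfunctions}\label{s:loc}
\subsection{Weak solutions}
From now on $A=A_{\rm D}$. We use $\sigma=z/h(x)$ throughout $\Omega$, and $\langle\psi,f\rangle$ denotes the extension of $\int_\Omega\psi f\,dx\,dz$. We call $\psi$ a \textit{weak solution} at $\lambda\in\mathcal I$ if
\begin{enumerate}
\item[(i)] $\psi\in L^2((0,1);H^{-n}_{\rm loc}(D))$, and $(1+\rho^2)^{-1/2}\chi\psi\in L^2((0,1);H^{-n}(\mR^n_{\rho,y}))$ for every cutoff $\chi$;
\item[(ii)] $\langle\psi,P_\lambda w\rangle=0$ for all $w\in C^\infty(\overline\Omega)$ that vanish on $\partial\Omega$ and near the shoreline.
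\end{enumerate}

\begin{lem}\label{le:trace}
A weak solution has zero trace on the lid and on the spacelike part of the bottom. Moreover, $\chi\psi\in\cX^{-1/4}$ for every cutoff $\chi$.
\end{lem}
\begin{proof}
Where the level sets of $\sigma$ are noncharacteristic, the equation has the form $\partial_\sigma^2\psi=\partial_\sigma B_1\psi+B_2\psi$, with tangential operators $B_j$ of order $j$. Each application of it gains one derivative in $\sigma$ and loses at most two tangential ones. Near $p_0$ all derivatives of the coefficients in $(\rho,y,\sigma)$ are bounded, so the same argument works in $e^{-\rho/4}H^{-N}$. Thus the traces exist. They vanish by (ii) and Green's formula.
\end{proof}

The next lemma is a case of the standard expansion in generalized eigenfunctions, see \cite{B68}.

\begin{lem}\label{le:exp}
Let the spectral measure $\mu$ of $u\in H$ be carried by the interior of $\mathcal I$. For $\mu$-almost every $\lambda$ there is a weak solution $\psi_\lambda$ such that, in the spaces appearing in {\rm(i)},
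\begin{equation}\label{eq:exp}
\phi(A)u=\int\phi(\lambda)\psi_\lambda\,d\mu(\lambda)\qquad(\phi\in L^2(\mu)).
\end{equation}
\end{lem}
\begin{proof}
We have $|v_z|^2dx\,dz=\jmath|v_\sigma|^2d\rho\,dy\,d\sigma$. So $v\mapsto\chi v$ is bounded from $H$ to $H_0^1(0,1)\otimes L^2(\mR^n)$. The embedding $H_0^1(0,1)\to L^2(0,1)$ is Hilbert--Schmidt, and so is multiplication by an $L^2$ function from $L^2(\mR^n)$ to $H^{-n}(\mR^n)$. Hence $v\mapsto(1+\rho^2)^{-1/2}\chi v$ is Hilbert--Schmidt from $H$ to $L^2((0,1);H^{-n})$. The same holds for localizations over compact subsets of $D$.

Compose countably many such maps with the isometry $\phi\mapsto\phi(A)u$. A Hilbert--Schmidt operator on $L^2(\mu)$ has a square integrable vector-valued kernel. These kernels agree on overlaps almost everywhere and give (i) and \eqref{eq:exp}.

For $w$ as in (ii) and $v\in H$ we have $\int(Av)\Delta w=\int v\,\partial_z^2w$. Taking $v=\phi(A)u$ shows that $\langle\psi_\lambda,\lambda\Delta w-\partial_z^2w\rangle=0$ almost everywhere. A countable dense family of functions $w$ gives (ii).
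\end{proof}

\subsection{Amplitudes on the singular spectrum}
Fix the factor $\chi_0$ of a cutoff. For $k\ne0$, $b\in C_0^\infty(\{|y|<r_0\})$, and $\zeta$ near $\mathcal I$, put
\[
w_\zeta:=\chi_0(r)\,b(y)\,e_k.
\]
By \eqref{eq:freeze}, all $(\rho,y,\sigma)$-derivatives of $r^2P_\zeta w_\zeta$ are $O(r^{1/2})$, uniformly for $\zeta$ close to $\mathcal I$. Hence $\langle\psi,P_\zeta w_\zeta\rangle$ is defined and continuous in $\zeta$ for each weak solution $\psi$. If $\psi$ is a weak solution at $\lambda$, its \textit{amplitudes} are
\[
a_{k,b}(\psi):=\langle\psi,P_\lambda w_\lambda\rangle.
\]

\begin{lem}\label{le:amp}
If the measure $\mu$ in Lemma~\ref{le:exp} is singular, then all amplitudes of $\psi_\lambda$ vanish for $\mu$-almost every $\lambda$.
\end{lem}
This statement is in the spirit of subordinacy theory \cite{GP87}.
\begin{proof}
Let $\zeta=s+i\eps\operatorname{sgn}k$, with $s\in\mathcal I$ and small $\eps>0$. Since $\partial_\lambda\omega>0$, we have $\re(i\xi_k)\ge\eps/C$. Therefore $|\nabla w_\zeta|\le Cr^{-1+\eps/C}$. The function $w_\zeta$ vanishes on both faces, so $w_\zeta\in H$ and $\|w_\zeta\|^2\le C/\eps$.

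For $v\in C_0^\infty(\Omega)$, and then for $v\in H$ by continuity,
\[
\int\nabla\big((\zeta-A)v\big)\cdot\nabla w_\zeta=-(1-\zeta)\int vP_\zeta w_\zeta.
\]
Take $v=(\zeta-A)^{-1}\phi(A)u$, use \eqref{eq:exp}, and pass to the supremum over unit vectors $\phi\in L^2(\mu)$. This gives
\[
\int\frac{\eps\,|\langle\psi_\lambda,P_\zeta w_\zeta\rangle|^2}{(\lambda-s)^2+\eps^2}\,d\mu(\lambda)\le C.
\]
Integrate in $s$ over an open interval $\mathcal J\subset\mathcal I$ and let $\eps\to0$. By Fatou's lemma,
\[
\pi\int_{\mathcal J}|a_{k,b}(\psi_\lambda)|^2\,d\mu(\lambda)\le C|\mathcal J|.
\]
Thus $|a_{k,b}|^2\mu$ is both absolutely continuous and singular, so it is zero. It suffices to consider countably many $b$.
\end{proof}

\subsection{Decay at the fixed points}
\begin{lem}\label{le:decay}
If all amplitudes of a weak solution $\psi$ vanish, then $\chi\psi\in\cX^{3/4}$ for some cutoff $\chi$.
\end{lem}
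\begin{proof}
Let $v:=\chi\psi$ with $\chi=\chi_0\chi_1$, and let $g:=v_\sigma|_{\sigma=0}$. The operator $L_0$ commutes with $\chi_1$, and $\chi_0'$ vanishes near $r=0$. So Lemma~\ref{le:trace} gives
\[
f:=L_0v=[L_0,\chi_0]\chi_1\psi+r[L_1,\chi]\psi-rL_1v\in\cX^{3/4}.
\]
Put $\sigma=1$ in \eqref{eq:dA} and differentiate in $\rho$. We get
\[
\big((I-W)g\big)\big(\rho+\log(1+\kappa),y\big)=-2\kappa\,\partial_\rho K_1f|_{\sigma=1}\in\cY^{3/4}.
\]
By Lemma~\ref{le:FO}, $g=g_0+g_\infty$, where $g_0\in\cY^{3/4}$ and $Wg_\infty=g_\infty$. Thus
\[
v=v_0+K_0g_\infty,\qquad v_0:=K_0g_0+K_1f\in\cX^{3/4}.
\]

The distribution $g_\infty$ is $1$-periodic in $\rho/\omega(y)$. Hence $g_\infty=\sum_lc_l(y)e^{i\xi_l\rho}$, with distributions $c_l$ and with convergence in the sense of distributions. At $\sigma=1$ we have $-v_0=K_0g_\infty=\omega c_0/(2\kappa)$. An element of $\cY^{3/4}$ that does not depend on $\rho$ is zero. So $c_0=0$, and
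\[
K_0g_\infty=\sum_{l\ne0}\frac{c_l}{2i\kappa\xi_l}\,e_l.
\]

Let $b$ be supported in the interior of $\{\chi_1=1\}$, and let $\theta_R(\rho):=\theta(\rho+R)$ with $\theta$ as in Lemma~\ref{le:flux}. Condition (ii) applies to $\theta_Rw_\lambda$. Therefore
\[
a_{k,b}(\psi)=\lim_{R\to\infty}\langle\psi,\theta_RPw_\lambda\rangle
=\lim_{R\to\infty}\int v\,[L,\theta_R](be_k)\,\jmath\,d\rho\,dy\,d\sigma.
\]
The last test function is supported where $|\rho+R|\le C$, and its derivatives grow polynomially in $R$. We may therefore replace $L$ by $L_0$, $\jmath$ by $\jmath(0,y)$, and then $v$ by $K_0g_\infty$, with errors $O(R^Me^{-3R/4})$ for some $M$. By Lemma~\ref{le:flux},
\[
a_{k,b}(\psi)=\int c_{-k}(y)\,\omega(y)\,\jmath(0,y)\,b(y)\,dy.
\]
So all $c_l$ vanish in a fixed neighborhood of $y=0$, where $v=v_0$. It remains to shrink the support of $\chi_1$.
\end{proof}

\section{Carleman estimates}\label{s:Carleman}
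\subsection{A multiplier inequality}
Fix $\lambda\in\mathcal I$. Let $v^\sharp$ be the gradient of $v$ with respect to $\fg$. For a real weight $\Phi$ with Hessian $\Phi''$ and a real constant $m$, put $X:=\Phi^\sharp$, $\beta:=m-\frac12P\Phi$, and
\begin{gather*}
E_1(v):=\Phi''(v^\sharp,v^\sharp)+\beta\fg(dv,dv),\qquad
E_2:=\Phi''(X,X)-\beta\fg(d\Phi,d\Phi),\\
E_3:=-\tfrac12\dv\big((P\Phi)X\big),\qquad
P^\tau:=e^{\tau\Phi}Pe^{-\tau\Phi}.
\end{gather*}
The following computation is classical.

\begin{lem}\label{le:mult}
Let $v\in C^\infty(\overline\Omega)$ be real and vanish on $\partial\Omega$ and near the shoreline. If $X$ points out of $\Omega$ on $\partial\Omega\cap\operatorname{supp}v$, then for $\tau\ge0$,
\[
\int_\Omega\big(E_1(v)+\tau^2E_2v^2+\tau E_3v^2\big)\le-\int_\Omega(P^\tau v)(Xv+mv).
\]
\end{lem}
\begin{proof}
We have $P^\tau=P+\tau^2\fg(d\Phi,d\Phi)-\tau(2X+P\Phi)$. Integrating by parts, we find that the three terms contribute to the right side, respectively,
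\begin{gather*}
\int E_1(v)-\frac12\int_{\partial\Omega}(X\cdot\nu)\,\fg(\nu,\nu)(\partial_\nu v)^2,\\
\tau^2\int E_2v^2,\qquad 2\tau\int(Xv)^2+\tau\int E_3v^2,
\end{gather*}
where $\nu$ is the outer normal. Throughout this section $v$ is supported where the boundary is spacelike, so $\fg(\nu,\nu)<0$.
\end{proof}

\subsection{Continuation along a spacelike face}
We need the theorem on reflection of singularities at hyperbolic points.

\begin{thm}[{\cite[Section~24.2]{H3}}]\label{th:refl}
Let an extendible distribution $\psi$ solve $P\psi=0$ on one side of a smooth spacelike hypersurface $\Sigma$ near $p\in\Sigma$, with zero trace. The null half-lines going from $p$ into this side form pairs with directions $\mathbf e_0\pm\mathbf e$, where $\mathbf e_0$ is the inner Lorentzian unit normal and $\mathbf e$ is a unit tangent vector. If, in every pair, $\psi$ is smooth near an initial open segment of one of the two half-lines, then $\psi$ is smooth up to $\Sigma$ near $p$.
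\end{thm}

Let $\Sigma$ be the lid or the spacelike part of the bottom. For $\tilde p\in\Sigma$, let $\Gamma(\tilde p)$ be the open timelike half-cone with vertex $\tilde p$ that opens into $\Omega$.

\begin{lem}\label{le:face}
Let $G\subset\Sigma$ be the part of $\Sigma$ over an open ball, let $p\in\overline G\cap\Sigma$, and let $U$ be a neighborhood of $p$. If a weak solution $\psi$ vanishes in $\Omega\cap U\cap\Gamma(\tilde p)$ for all $\tilde p\in G\cap U$, then $\psi$ vanishes near $p$.
\end{lem}
\begin{proof}
Choose affine coordinates $(s_1,y,s_0)$ centered at $p$ so that $P=\partial_{s_1}^2+\Delta_y-\partial_{s_0}^2$ and, near $p$,
\[
\Omega=\{f>0\},\quad f=s_0-\gamma(s_1,y),\quad \gamma=O(s_1^2+|y|^2),\quad G\supset\Sigma\cap\{d<0\},
\]
where $d:=s_1+C_1|y|^2$. If $f>0$ and $d<f/2$ at a point close to $p$, then this point lies in $\Gamma(\tilde p)$ for the point $\tilde p\in G$ over $(s_1-f/2,y)$. So, near $p$,
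\begin{equation}\label{eq:supp}
\operatorname{supp}\psi\subset\{0\le f\le2d\}.
\end{equation}
In each pair of null half-lines, one has $s_1\le0$, and an initial segment of it misses this set. By Theorem~\ref{th:refl}, $\psi$ is smooth near $p$.

Take
\[
\Phi:=-s_1+\tfrac14s_0+\tfrac32M(s_1^2+s_0^2)-\tfrac12M|y|^2,
\]
and choose $m$ so that $\beta=2M$. Then $E_1(v)=M(5v_{s_1}^2+|\nabla_yv|^2+v_{s_0}^2)$. At $p$ we have $E_2=21M/16$, and $X=(-1,0,-1/4)$ points outward. By Lemma~\ref{le:mult},
\begin{equation}\label{eq:smoothC}
\tau\|e^{\tau\Phi}v\|_{L^2}\le C\|e^{\tau\Phi}Pv\|_{L^2}
\end{equation}
for large $\tau$ and for smooth $v$ supported near $p$ and vanishing on $\Sigma$.

On the set in \eqref{eq:supp},
\[
\Phi\le-d/2+(C_2-M/2)|y|^2+O(d^2+|y|^4),
\]
with $C_2$ independent of $M$. For $M>2C_2$, the function $\Phi$ is therefore negative on this set in a punctured neighborhood of $p$. Apply \eqref{eq:smoothC} to $v=\theta\psi$, where $\theta$ has small support and equals $1$ near $p$. For some $\eta>0$ we have $\Phi\le-\eta$ on $\operatorname{supp}Pv$. Letting $\tau\to\infty$, we find that $v=0$ where $\Phi>-\eta$.
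\end{proof}

\subsection{Key lemma}
\begin{lem}\label{le:key}
If $\psi$ is a weak solution and $\chi\psi\in\cX^{3/4}$ for some cutoff $\chi$, then $\psi$ vanishes near $p_0$.
\end{lem}
\begin{proof}
There are five steps. The weight is a function of a nearly Lorentzian distance to the shoreline, compare \cite{IK09}. Since $\psi$ is only a distribution, the estimate has to be moved to Sobolev spaces of negative order.

\medskip\noindent
\textbf{1. Choice of the weight.}
At $p_0$ the covectors $dr/\kappa$ and $dz$ are $\fg$-orthonormal, and $\kappa<1$. A Lorentz boost produces linear combinations $s_1,s_0$ of $r$ and $z$ with two properties. The Gram matrix of $ds_1,ds_0$ at $p_0$ is $\operatorname{diag}(1,-1)$, and $\Omega=\{|s_0|<\vartheta s_1\}$ near $p_0$ for some $\vartheta<1$. In particular $s_1\asymp r$. Put
\[
\Phi:=-2(s_1^2-bs_0^2)^{1/4}-|y|^2,\qquad m:=0,
\]
where $b<1$ is close to $1$.

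Consider first the flat model in which $P=\partial_{s_1}^2+\Delta_y-\partial_{s_0}^2$, $b=1$, and $|y|^2$ is omitted. Writing $s_1=\varrho\cosh\theta$ and $s_0=\varrho\sinh\theta$, we have
\[
\Phi=-2\varrho^{1/2},\qquad
\Phi''=\varrho^{-3/2}\big(\tfrac12d\varrho^2+\varrho^2d\theta^2\big),\qquad
P\Phi=-\tfrac12\varrho^{-3/2}.
\]
Hence
\[
E_1(v)=\tfrac14\varrho^{-3/2}\big(3v_\varrho^2+3\varrho^{-2}v_\theta^2+|\nabla_yv|^2\big),\quad
E_2=\tfrac14\varrho^{-5/2},\quad E_3=\tfrac14\varrho^{-3}.
\]

In the actual situation, the derivatives of $\Phi$ of order $j\le3$ are $O(r^{1/2-j})$. The term $|y|^2$ and the nonlinearity of $s_1,s_0$ contribute $o(r^{1/2-j})$ for $j=1,2,3$. So $r^{3/2}E_1$, $r^{5/2}E_2$, and $r^3E_3$ approach their model values uniformly as $(x,z)\to p_0$ and $b\to1$. Fix $b<1$ so that, near $p_0$,
\[
E_1(v)\ge C^{-1}r^{-3/2}|\nabla v|^2,\qquad E_2\ge0,\qquad E_3\ge0.
\]
On the faces $\pm s_0=\vartheta s_1$,
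\[
X(\pm s_0-\vartheta s_1)=(s_1^2-bs_0^2)^{-3/4}s_1\big((1-b)\vartheta+o(1)\big)
\]
as $(x,z)\to p_0$. Thus $X$ points outward near $p_0$.

\medskip\noindent
\textbf{2. The estimate in $L^2$.}
Since $|X|\le Cr^{-1/2}$, Lemma~\ref{le:mult} gives
\[
\int_\Omega r^{-3/2}|\nabla v|^2\le C\int_\Omega r^{1/2}|P^\tau v|^2\qquad(\tau\ge1).
\]
Put $v=r^{3/4}w$ and $\bZ w:=(w,w_\sigma,w_\rho,r\nabla_yw)$. Let $\cL_\tau$ be the operator $r^{5/4}P^\tau r^{3/4}$ divided by its coefficient of $\partial_\sigma^2$. With the Poincar\'e inequality in $\sigma$, we obtain
\begin{equation}\label{eq:C0}
\|\bZ w\|_0\le C\|\cL_\tau w\|_0,
\end{equation}
where $\|\cdot\|_0$ is the norm of $L^2(d\rho\,dy\,d\sigma)$ and $C$ is independent of $\tau$. By density, \eqref{eq:C0} holds for all $w\in H^2(\mR^n\times(0,1))$ with zero traces and with support in a fixed box $\{r,|y|<r_1\}$.

The weight has the form $r^{1/2}\phi(\sigma)-|y|^2$ with $\phi$ smooth. By Section~\ref{s:coord},
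\begin{equation}\label{eq:Ltau}
\cL_\tau w=w_{\sigma\sigma}+\partial_\rho(a_1w_\sigma+a_2w_\rho)
+\sum_j\partial_{y_j}(r\,\mathbf a_j\cdot\bZ w)+\mathbf b_\tau\cdot\bZ w.
\end{equation}
Here $a_1,a_2,\mathbf a_j$ are smooth in $(r,y,\sigma)$ and independent of $\tau$, while $\mathbf b_\tau$ and its $(\rho,y)$-derivatives are $O(\tau^2)$.

\medskip\noindent
\textbf{3. A regularizing operator.}
Fix a large $N$. Let $k$ be the product of the inverse Fourier transform of $(1+|\xi|^2)^{-N/2}$ with a nonzero smooth function that is supported in the unit ball of $\mR^n$ and has nonnegative Fourier transform. Then $\widehat k$ is a symbol of order $-N$, and $\widehat k\asymp(1+|\xi|^2)^{-N/2}$.

Let $\eps>0$ be small and let $R:=\tau^3$. Denote by $\Lambda$ the convolution with $k$ in the variables
\[
(\tilde\rho,\tilde y):=(R\rho,Ry/\eps).
\]
Let $\|\cdot\|_s$ be the norm of $L^2((0,1);H^s)$ in these variables, with the measure normalized so that $\|\cdot\|_0$ is as above. With constants independent of $\eps$ and $R$, we have $\|\Lambda f\|_0\asymp\|f\|_{-N}$ and
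\begin{equation}\label{eq:Lam}
\|[\Lambda,a]f\|_1\le C[a]\,\|f\|_{-N},\qquad
\|(\Lambda-r\Lambda r^{-1})f\|_1\le CR^{-1}\|f\|_{-N}.
\end{equation}
Here $[a]$ is the supremum of the $(\tilde\rho,\tilde y)$-derivatives of $a$ of orders from $1$ to some $M(N)$. The first bound is the standard commutator estimate. The second holds because $\Lambda-r\Lambda r^{-1}$ has the kernel $(1-e^{\tilde\rho/R})k$, and the Fourier transform of $\tilde\rho k$ has order $-N-1$.

\medskip\noindent
\textbf{4. The estimate in negative norms.}
Let $w$ have zero traces and support in $\{r,|y|\le\eps^2\}$, and let $\partial_\sigma^jw\in L^2((0,1);H^{-N+2})$ for $j\le2$. For large $\tau$, estimate \eqref{eq:C0} applies to $\Lambda w$.

Only the values of the coefficients in $\{r,|y|\le2\eps^2\}$ matter. Write each $a_i$ as $a_i|_{r=0}$ plus a multiple of $r$. Cut off these multiples of $r$, as well as $r\mathbf a_j$ and $\mathbf b_\tau$, at $r\asymp\eps^2$, and cut off all coefficients in $y$ at the scale $r_0$. Then
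\[
[a_i]\le C\eps/R,\qquad |r\mathbf a_j|\le C\eps^2,\qquad
[r\mathbf a_j]\le C\eps^2/R,\qquad [\mathbf b_\tau]\le C\tau^2/R.
\]
The vector $\Lambda\bZ w-\bZ\Lambda w$ has only the components $(\Lambda-r\Lambda r^{-1})r\nabla_yw$. They do not occur in the $\partial_\rho$-term of \eqref{eq:Ltau}. Since $\partial_\rho=R\partial_{\tilde\rho}$ and $\nabla_y=(R/\eps)\nabla_{\tilde y}$, the bounds \eqref{eq:Lam} give
\begin{align*}
\|[\Lambda,\cL_\tau]w\|_0
&\le C\Big(R\cdot\frac\eps R+\frac R\eps\cdot\frac{\eps^2}R+\frac{\tau^2}R\Big)\|\bZ w\|_{-N}\\
&\le C(\eps+\tau^{-1})\|\bZ w\|_{-N}.
\end{align*}
They also give $\|\bZ w\|_{-N}\le C\|\bZ\Lambda w\|_0$ for large $\tau$. Now fix $\eps$ so small that the commutator is absorbed in \eqref{eq:C0}. Then, for all large $\tau$,
\begin{equation}\label{eq:CN}
\|w\|_{-N}\le C\|\cL_\tau w\|_{-N}.
\end{equation}

\medskip\noindent
\textbf{5. Vanishing of $\psi$.}
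By the hypothesis, $N$ can be chosen so that $\partial_\sigma^j(r^{-3/4}\chi\psi)\in L^2((0,1);H^{-N+2})$ for $j\le2$. Having fixed $N$ and then $\eps$, shrink the support of $\chi$ to $\{r,|y|\le\eps^2\}$. By Lemma~\ref{le:trace}, we may apply \eqref{eq:CN} to $w:=r^{-3/4}e^{\tau\Phi}\chi\psi$.

Up to a smooth factor, $\cL_\tau w$ equals $e^{\tau\Phi}r^{-3/4}[L,\chi]\psi$. On the support of $d\chi$ we have $\Phi\le-3\eta$ for some $\eta>0$. The scaled and unscaled Sobolev norms differ at most by powers of $\tau$. So the unscaled norm of $w$ in $L^2((0,1);H^{-N})$ is $O(e^{-2\eta\tau})$. Pair $w$ with $e^{-\tau\Phi}f$, where $f\in C_0^\infty(\Omega)$ is supported in $\{\Phi>-\eta\}$, and let $\tau\to\infty$. It follows that $\chi\psi=0$ in $\{\Phi>-\eta\}$.
\end{proof}

\section{Absolute continuity of the spectrum}\label{s:ac}
\subsection{Continuation through the basin}
We use the following global form of Holmgren's theorem.

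\begin{thm}[{\cite[Theorem~8.6.8]{H1}}]\label{th:Holm}
Let $O_1\subset O_2$ be open convex sets such that every characteristic hyperplane of $P$ that meets $O_2$ also meets $O_1$. A distribution that solves $P\psi=0$ in $O_2$ and vanishes in $O_1$ vanishes in $O_2$.
\end{thm}

Put
\[
\cC:=\{(x,x')\in D\times D_\lambda:|x-x'|<ch(x')\}.
\]
This open set parametrizes the timelike chords from $p=(x,0)$ to $p'=(x',h(x'))$. The \textit{diamond} of such a chord is $\Gamma(p)\cap\Gamma(p')\cap\Omega$.

\begin{lem}\label{le:geom}
Suppose $\lambda<\lambda_*$ or $\Omega$ is convex. Then $\cC$ is connected, each diamond is convex and contains its open chord, and the diamonds cover $\Omega$.
\end{lem}
\begin{proof}
Let $\lambda<\lambda_*$, so that $D_\lambda=D$. Following a segment from $x'$, we see that $z\ge0$ and $|x-x'|<c(h(x')-z)$ imply $x\in D$ and $h(x)>z$. So $\Gamma(p)\cap\Gamma(p')\subset\Omega$, and the fibers of $\cC$ over $x'$ are balls centered at $x'$. The vertical chords cover $\Omega$. This proves all three claims.

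Let $\Omega$ be convex, that is, let $h$ be concave. The claim about each diamond is clear. A trajectory of $\dot x=\nabla h(x)$ stays in a compact subset of $D$, and $|\nabla h|$ does not increase along it. It accumulates on the set of maximum points of $h$, which is a convex subset of $D_\lambda$. Hence $D_\lambda$ is connected. The fiber of $\cC$ over $x'$ is convex and contains $x'$, so $\cC$ is connected too.

Finally, let $(x,z)\in\Omega$, and follow the trajectory from $x$. Until it enters $D_\lambda$, the function $ch$ grows at least as fast as arc length. Since $z<h(x)$, shortly after the entry time we reach a point $x'\in D_\lambda$ with $|x-x'|<c(h(x')-z)$. Then $(x,x')\in\cC$, and the corresponding diamond contains $(x,z)$.
\end{proof}

\begin{thm}\label{th:UC}
Suppose $\lambda\in\mathcal I$, and suppose that $\lambda<\lambda_*$ or $\Omega$ is convex. A weak solution that vanishes near $p_0$ vanishes in $\Omega$.
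\end{thm}
\begin{proof}
Let $\cC_0\subset\cC$ be the set of chords such that $\psi$ vanishes near the closed chord. It is open, and it contains the short vertical chords near $p_0$. A characteristic hyperplane that meets a diamond separates the endpoints of the chord, so it meets the open chord. By Theorem~\ref{th:Holm}, $\psi$ vanishes in the diamond of every chord in $\cC_0$.

Assume that $\cC_0\ne\cC$. As $\cC$ is connected, there is an open ball $B\subset\cC_0$ with $\overline B\subset\cC$ whose boundary contains a chord $[p,p']\notin\cC_0$. Each interior point of this chord lies in the diamond of a nearby chord in $B$, so $\psi$ vanishes near it.

The endpoints on the lid of the chords in $B$ fill an open ball $G$ with $p\in\overline G$. These chords are uniformly timelike and their lengths are bounded below. Hence there is a neighborhood $U$ of $p$ such that, for each $\tilde p\in G\cap U$, the set $\Omega\cap U\cap\Gamma(\tilde p)$ lies in the diamond of a chord in $B$. By Lemma~\ref{le:face}, $\psi$ vanishes near $p$. The same argument applies at $p'$. Thus $[p,p']\in\cC_0$, a contradiction.

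So $\cC_0=\cC$, and $\psi=0$ by Lemma~\ref{le:geom}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Let $\mathcal I$ be a compact subinterval of $(0,\lambda_*)$ in case (a), and of $(0,\lambda^*)$ in case (b). Let $u\in H_0^1(\Omega)$ have a singular spectral measure $\mu$ carried by the interior of $\mathcal I$. Atoms are allowed. Let $\psi_\lambda$ be the weak solutions given by Lemma~\ref{le:exp}.

For $\mu$-almost every $\lambda$, the amplitudes of $\psi_\lambda$ vanish by Lemma~\ref{le:amp}. For such $\lambda$, Lemmas~\ref{le:decay} and~\ref{le:key} show that $\psi_\lambda$ vanishes near $p_0$, and Theorem~\ref{th:UC} gives $\psi_\lambda=0$. Formula \eqref{eq:exp} with $\phi=1$ yields $u=0$. Since $\mathcal I$ is arbitrary, $A_{\rm D}$ has neither eigenvalues nor singular continuous spectrum in the stated intervals.
\qed

\begin{thebibliography}{99}
\bibitem{BR17} G.~Backus and M.~Rieutord, \textit{Completeness of inertial modes of an incompressible inviscid fluid in a corotating ellipsoid}. Phys. Rev. E \textbf{95} (2017), 053116.

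\bibitem{B68} Yu.~M. Berezanskii, \textit{Expansions in Eigenfunctions of Selfadjoint Operators}. Amer. Math. Soc., Providence, 1968.

\bibitem{BKM96} A.~Boutet de Monvel, G.~Kazantseva, and M.~M\u antoiu, \textit{Some anisotropic Schr\"odinger operators without singular spectrum}. Helv. Phys. Acta \textbf{69} (1996), 13--25.

\bibitem{CS20} Y.~Colin de Verdi\`ere and L.~Saint-Raymond, \textit{Attractors for two-dimensional waves with homogeneous Hamiltonians of degree $0$}. Comm. Pure Appl. Math. \textbf{73} (2020), 421--462.

\bibitem{CV23} Y.~Colin de Verdi\`ere and J.~Vidal, \textit{The spectrum of the Poincar\'e operator in an ellipsoid}. arXiv:2305.01369.

\bibitem{DWZ25} S.~Dyatlov, J.~Wang, and M.~Zworski, \textit{Mathematics of internal waves in a two-dimensional aquarium}. Anal. PDE \textbf{18} (2025), 1--92.

\bibitem{GP87} D.~J. Gilbert and D.~B. Pearson, \textit{On subordinacy and analysis of the spectrum of one-dimensional Schr\"odinger operators}. J. Math. Anal. Appl. \textbf{128} (1987), 30--56.

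\bibitem{H1} L.~H\"ormander, \textit{The Analysis of Linear Partial Differential Operators I}. Springer, Berlin, 1983.

\bibitem{H3} L.~H\"ormander, \textit{The Analysis of Linear Partial Differential Operators III}. Springer, Berlin, 1985.

\bibitem{IK09} A.~D. Ionescu and S.~Klainerman, \textit{Uniqueness results for ill-posed characteristic problems in curved space-times}. Comm. Math. Phys. \textbf{285} (2009), 873--900.

\bibitem{J41} F.~John, \textit{The Dirichlet problem for a hyperbolic equation}. Amer. J. Math. \textbf{63} (1941), 141--154.

\bibitem{KKL} A.~Yu. Karlovich, Yu.~I. Karlovich, and A.~B. Lebre, \textit{Sufficient conditions for Fredholmness of singular integral operators with shifts and slowly oscillating data}. arXiv:1009.5656.

\bibitem{L24} Z.~Li, \textit{Internal waves in aquariums with characteristic corners}. Preprint, 2024.

\bibitem{LWW} Z.~Li, J.~Wang, and J.~Wunsch, \textit{Internal waves in a 2D subcritical channel}. Preprint, 2024.

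\bibitem{M81} E.~Mourre, \textit{Absence of singular continuous spectrum for certain self-adjoint operators}. Comm. Math. Phys. \textbf{78} (1981), 391--408.

\bibitem{R73} J.~V. Ralston, \textit{On stationary modes in inviscid rotating fluids}. J. Math. Anal. Appl. \textbf{44} (1973), 366--383.

\bibitem{S54} S.~L. Sobolev, \textit{On a new problem of mathematical physics}. Izv. Akad. Nauk SSSR Ser. Mat. \textbf{18} (1954), 3--50.

\bibitem{T94} S.~D. Troitskaya, \textit{On non-almost-periodicity of solutions of the Sobolev problem in domains with edges}. Russian Acad. Sci. Izv. Math. \textbf{45} (1995), 97--124.

\bibitem{T10} S.~D. Troitskaya, \textit{Behavior as $t\to\infty$ of solutions of a problem in mathematical physics}. Russ. J. Math. Phys. \textbf{17} (2010), 342--362.

\bibitem{W69} C.~Wunsch, \textit{Progressive internal waves on slopes}. J. Fluid Mech. \textbf{35} (1969), 131--144.
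\end{thebibliography}

\end{document}
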